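\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\WA}{\mathbb A}
\renewcommand{\P}{\mathbf P}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\kk}{\mathsf k}
\newcommand{\hh}{\mathfrak h}
\newcommand{\al}{\alpha}
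\newcommand{\be}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\dl}{\delta}
\newcommand{\Dl}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\Ld}{\Lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\dt}{\partial_t}
\newcommand{\nb}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\ind}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Freezing of the hyperbolic sine-Gordon dynamics]
{Freezing of the hyperbolic sine-Gordon dynamics beyond $6\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit of the renormalized Gibbs dynamics for the hyperbolic stochastic damped sine-Gordon equation on the two-dimensional torus in the range $6\pi<\be^2<8\pi$. The sine-Gordon measure and the parabolic model are subcritical in this range. We prove that the hyperbolic dynamics nevertheless freezes: as the frequency cutoff is removed, the field becomes constant in time. The cause is a divergent friction exerted by the high frequencies. For every $\be^2>6\pi$, we also show that a suitably vanishing coupling constant leads to a linear stochastic wave equation with an explicit additional friction and the matching additional noise.
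\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hyperbolic sine-Gordon model}

This paper concerns the stochastic damped sine-Gordon equation
\begin{equation}\label{SG}
\dt^2u+\dt u+(1-\Dl)u+\g\sin(\be u)=\sqrt2\,\xi
\end{equation}
on $\T^2=(\R/2\pi\Z)^2$, where $\xi$ is a space-time white noise, $\be>0$, and $\g\in\R$. Formally, it preserves the product of the sine-Gordon measure for $u$ and the white noise measure for $\dt u$.

Oh, Robert, Sosoe, and Wang \cite{ORSW} constructed the renormalized invariant dynamics for $\be^2<2\pi$ and asked what happens for larger $\be^2$; see also \cite{GHOZ}. Zine \cite{Zine} extended the construction up to $\be^2\approx2.046\pi$. He also discovered that the variance of the imaginary multiplicative chaos of the linear solution blows up at $\be^2=6\pi$, and on this basis he singled out $6\pi$ as the critical value for \eqref{SG}. In contrast, the parabolic model is locally well-posed for all $\be^2<8\pi$ \cite{HS,CHS}, and the sine-Gordon measure exists in the same range; see \cite{BRV} and the references there.

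Variance blowup rules out an expansion around the linear solution. It does not say what the nonlinear solutions do. These are stationary with tight marginals, and they might well converge to a non-trivial dynamics that perturbation theory does not see. We show that for $6\pi<\be^2<8\pi$ they do not, and we identify their limit.

\subsection{Main results}

Fix a radial, radially non-increasing function $\chi$ on $\R^2$ with $\chi(\xi)=1$ for $|\xi|\le\frac12$ and $\chi(\xi)=0$ for $|\xi|\ge1$. We take $\chi$ in a Gevrey class: $\|\nb^m\chi\|_{L^\infty}\le C^{m+1}(m!)^2$. Let $\P_N$ be the Fourier multiplier with symbol $\chi(\cdot/N)$. Let $\mu_1$ be the Gaussian measure with covariance $(1-\Dl)^{-1}$, let $\mu_0$ be the white noise measure, and set
\[
\g_N=\exp\Big(\frac{\be^2}2\,\E_{\mu_1}\big[(\P_Nu(x))^2\big]\Big)\sim N^{\frac{\be^2}{4\pi}}.
\]
As in \cite{ORSW,Zine}, let $u_N$ solve the renormalized truncated equation
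\begin{equation}\label{SGN}
\dt^2u_N+\dt u_N+(1-\Dl)u_N+\g\g_N\P_N\sin(\be\P_Nu_N)=\sqrt2\,\xi,
\end{equation}
with initial data independent of $\xi$ and distributed according to the invariant measure
\[
d\vec\rho_N(u,v)=Z_N^{-1}\exp\Big(\frac{\g\g_N}\be\int_{\T^2}\cos(\be\P_Nu)\,dx\Big)d\mu_1(u)\,d\mu_0(v).
\]

\begin{theorem}\label{THM:1}
Let $6\pi<\be^2<8\pi$ and $\g\ne0$. Then, for all $T,\eps>0$, the laws of $u_N(0)$ are tight in $H^{-\eps}(\T^2)$ and
\[
\lim_{N\to\infty}\E\Big[\sup_{0\le t\le T}\|u_N(t)-u_N(0)\|_{H^{-\eps}}^2\Big]=0.
\]
Moreover, there is no $s\in\R$ for which a subsequence of $(u_N,\dt u_N)$ converges in law in $C([0,T];H^s\times H^{s-1})$.
\end{theorem}

Thus the convergence theorem of \cite{ORSW} fails throughout $(6\pi,8\pi)$, in agreement with Zine's prediction. The field stops moving, although its velocity is a white noise at each fixed time.

Our second result exhibits the mechanism. For $(t,x)\in\R\times\R^2$, define
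\begin{equation}\label{J}
\J(t,x)=\exp\Big(-\frac{\be^2}{4\pi^2}\int_{\R^2}\chi(\xi)^2\,
\frac{1-\cos(t|\xi|)\cos(x\cdot\xi)}{|\xi|^2}\,d\xi\Big)
\sim\jb{(t,x)}^{-\frac{\be^2}{2\pi}}.
\end{equation}
This function is integrable on $\R^3$ exactly when $\be^2>6\pi$. In that case, put
\[
c_\be=\frac14\int_{\R^3}\J,\qquad
\Si_N=c_\be\,\g^2\g_N^2N^{-3}\sim\g^2N^{\frac{\be^2}{2\pi}-3}.
\]

\begin{theorem}\label{THM:2}
Let $\be^2>6\pi$, and let $\g$ depend on $N$ in such a way that $\Si_N\to\Si\in[0,\infty)$. Then, for all $T,\eps>0$, $u_N$ converges in law in $C([0,T];H^{-\eps}(\T^2))$ to the stationary solution of
\begin{equation}\label{OU}
\dt^2u+(1+\Si)\dt u+(1-\Dl)u=\sqrt{2(1+\Si)}\,\xi.
\end{equation}
The finite-dimensional distributions of $(u_N,\dt u_N)$ converge to those of $(u,\dt u)$.
\end{theorem}

No smallness of $\Si$ is assumed. The frequencies near the cutoff act as a heat bath with friction coefficient $\Si_N$, and Theorem \ref{THM:1} corresponds to $\Si=\infty$.

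The main difficulty is that the friction acts on the time scale $\Si_N^{-1}$, on which the bath itself is no longer close to a free wave. We get around this with the logarithmic correlations of the field. The observable $e^{i\be\P_Nu}$ is concentrated in Wiener chaoses of order about $\log N$, so that it loses its memory after a time $(\Si_N\log N)^{-1}$. In Section \ref{SEC:4}, we use this to construct correctors for the generator, by a damped Duhamel expansion with $O(\log\log N)$ terms. Their norms are Coulomb gas integrals. In Section \ref{SEC:3}, we show that only configurations made of tight neutral pairs contribute to such integrals. Section \ref{SEC:2} contains what we need on the Gibbs measure, and the theorems are proved in Section \ref{SEC:5}.

\begin{remark}\rm
Limits beyond variance blowup, obtained by inserting a vanishing constant, were introduced by Hairer \cite{Hairer} and studied for dispersive equations in \cite{LLOT,LLLOT}. There, a divergent stochastic object turns into a noise. Theorem \ref{THM:2} is of this type, with the difference that a dissipation appears as well. Theorem \ref{THM:1} involves no vanishing constant. In physics, the renormalization of the mobility of an interface by a periodic potential is discussed in \cite{NG}.
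\end{remark}

\begin{remark}\rm
Several of our tools come from earlier work. The effective potential in Section \ref{SEC:2} follows \cite{BK,LRV}, and Lemma \ref{LEM:subG} is the Gaussian domination of \cite{FP}. Cancellations by charge conjugation are used for the parabolic and static models in \cite{CHS,BRV}. For correctors and $H^{-1}$-estimates, see \cite{KLO}, and see \cite{CGT} for their use in weak coupling limits. Damping the late terms of a Duhamel expansion is an idea from \cite{EY,LS}.
\end{remark}

\begin{remark}\rm
We do not treat the endpoint $\be^2=6\pi$, where we expect a friction of order $\log N$. For $6\pi<\be^2<8\pi$, we expect $u_N(\Si_Nt)$ to converge to the parabolic sine-Gordon dynamics. This is not proved here.
\end{remark}

\section{Rescaling and the Gibbs measure}\label{SEC:2}

\subsection{Rescaling and notations}

Given $R\ge1$, we replace $(u,v)$ by $(u(\cdot/R),R^{-1}v(\cdot/R))$, defined on $\T_R^2=(\R/2\pi R\Z)^2$, and set
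\[
M=N/R,\qquad g=\g\g_NR^{-2},\qquad\omega=(R^{-2}-\Dl)^{1/2}.
\]
Then $c_\be g^2M^{-3}=\Si_N/R$. Under the Gibbs measure, now denoted by $\rho$, $v$ is a white noise independent of $u$. The law of $u$ has a density proportional to $e^{V(\be\P_Mu)}$, where $V(X)=\frac g\be\int\cos X$, with respect to the Gaussian measure with covariance $\omega^{-2}$. We do not rescale time. The generator of \eqref{SGN} is then $R\A-\NN$, where $\A=\A_0+\GG$ and
\[
\A_0=\jb{v,\nb_u}-\jb{\omega^2u,\nb_v},\quad
\GG=-g\jb{\P_M\sin(\be\P_Mu),\nb_v},\quad
\NN=-\Dl_v+\jb{v,\nb_v}.
\]
All our observables depend on finitely many Fourier modes. The operator $\A$ is antisymmetric in $L^2(\rho)$, and $\NN$ is the number operator in $v$. We write $(\cdot,\cdot)$ for the inner product in $L^2(\rho)$, and $\|F\|_j=\|(1+\NN)^{j/2}F\|_{L^2(\rho)}$.

In Sections \ref{SEC:2}--\ref{SEC:4}, we assume that $\al:=\frac{\be^2}{4\pi}>\frac32$ and
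\begin{equation}\label{hyp}
M\to\infty,\qquad1\le R\le M^{C_0},\qquad c_\be g^2M^{-3}\to\Si\in[0,\infty).
\end{equation}
We use the parameters
\[
\kappa=\min(\al-\tfrac32,\tfrac14),\quad r_0=M^{-0.99},\quad\tau=M^{-0.01},\quad
K=M^\dl,\quad\Ld=\al\log M,
\]
where $\dl=\dl(\be)>0$ is sufficiently small. The notation $A\lea B$ means that
\[
A\le\exp\big(\sqrt{\log M}\,(\log\log M)^C\big)B.
\]
It is stable under products of $(\log\log M)^{O(1)}$ factors. A quantity is \emph{negligible} if it is $O(e^{-c(\log M)^2})$ for some $c>0$.

We write $z=(t,x)$ and $y=(y_0,y')$ for space-time points, put $\dl_yf(z)=f(z)-f(z-y)$, and identify multipliers with their kernels. With $D(t)=\omega^{-1}\sin(t\omega)$, set
\begin{align*}
\Psi(t)&=\be\P_M\big(\cos(t\omega)u+D(t)v\big),&G(t)&=\ind_{t>0}\,\be\P_M^2D(t),\\
\dot\G_s(t)&=\be^2s\partial_s(\P_s^2)\,\omega^{-2}\cos(t\omega),&
\G_{s,r}&=\int_s^r\dot\G_{s'}\frac{ds'}{s'}.
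\end{align*}
Let $\D(z,z')$ be the kernel of $\be^2\P_M^2D(t)D(t')$. For $|t|\le2$ and $s\ge1$, Poisson summation and stationary phase give the usual wave kernel bound
\begin{equation}\label{ker1}
|\nb_z^j\dot\G_s(z)|\les s^j\jb{sz}^{-\frac12}\jb{s(|t|-|x|)}^{-3},
\end{equation}
uniformly in $R$. The same bound holds for any smooth dyadic piece of $\omega^{-2}\cos(t\omega)$ at frequency $s$. Since $\dot\G_s(0)=2\al+O(s^{-1})$, it follows that
\begin{gather}
\G_{s,r}(z)=2\al\log_+\frac1{s(|z|+r^{-1})}+O(1),\label{ker2}\\
\|\dot\G_s(t)\|_{L^1(\text{disc of radius }d)}\les s^{-\frac32}\min(1,d)^{\frac12},\qquad
\|\dot\G_s(0,\cdot)\|_{L^1}\les s^{-2},\label{ker3}\\
|\dl_y\G_{s,r}(z)|\les(r_0/|t|)^{\frac12}\qquad\text{for }|y|\le2r_0,\ |t|\ge4r_0.\label{ker4}
\end{gather}
We apply these bounds to $\D$ and similar kernels through the identity
\begin{equation}\label{DD}
2D(t)D(t')=\omega^{-2}\big(\cos((t-t')\omega)-\cos((t+t')\omega)\big),
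\end{equation}
noting that the frequencies $|\xi|\le1$ contribute a function with bounded derivatives. Also, $\|G(t)\|_{L^1}\les|t|$. Finally, the Gevrey condition makes the kernel of $\P_s$ decay like $e^{-c(s|x|)^{1/2}}$. By finite speed of propagation, $G$ and $\dot\G_s$ have the corresponding decay outside the light cone.

\subsection{Expansion of the Gibbs measure}

On a probability space with measure $\PP$, let $(\Psi_s)_{K\le s\le M}$ be a centered Gaussian process with independent increments in $s$, such that $\Psi_s$ has covariance $\be^2\P_s^2\omega^{-2}\cos((t-t')\omega)$. Let $(\F_s)$ be its filtration, and put $X_s=\Psi_s(0)$ and $\varphi=\Psi_K$. Under the probability measure $\QQ\propto e^{V(X_M)}\PP$, the field $\Psi_M$ has the law of $\Psi$ under $\rho$, and we identify the two. The modes of $(u,v)$ with $|\xi|\le K/2$ are then $\F_K$-measurable.

\begin{lemma}\label{LEM:subG}
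For every real linear functional $\zeta$ of the process, $\E_\QQ[e^\zeta]\le C_\be e^{\frac12\E[\zeta^2]}$. The same holds for linear functionals of $(u,v)$ under $\rho$, with the variance taken at $g=0$.
\end{lemma}

\begin{proof}
Let $Z_g(h)=\E[e^{V(X_M+h)}]$. By the Cameron--Martin formula, $\E_\QQ[e^\zeta]=e^{\frac12\E[\zeta^2]}Z_g(h)/Z_g(0)$ with $h=\E[\zeta X_M]$. Expanding in powers of $g$ gives $Z_g(h)\le Z_{|g|}(0)$, which settles the case $g\ge0$. If $g<0$, then $Z_g(0)=Z_{|g|}(\pi)$. The shift $h\equiv\pi$ comes from a functional with variance $4\pi^4/\be^2$. Hence Jensen's inequality and evenness give $Z_{|g|}(\pi)\ge e^{-2\pi^4/\be^2}Z_{|g|}(0)$.
\end{proof}

In particular, the following $\F_K$-measurable event has a complement of negligible probability:
\[
\Omega_0=\big\{\|\varphi\|_{C^4([0,1]\times\T^2_R)}+\|\cos(t\omega)X_K\|_{C^4([0,1]\times\T^2_R)}\le K^5\big\}.
\]

For a charge configuration $q=\sum_{i=1}^j\s_i\dl_{z_i}$ with $\s_i=\pm1$, write $q(\Psi)=\sum\s_i\Psi(z_i)$ and $\G(q,q')=\sum\s_i\s'_l\G(z_i-z_l')$. If $q$ is neutral, let $d(q)$ be the least total length of a matching between its positive and its negative charges. Otherwise, let $d(q)=\infty$. Put
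\[
w_s(q)=\min(1,s\,d(q)),\qquad\varpi_s(q)=\jb{Mw_s(q)/s}^\kappa.
\]
For translation invariant measures on configurations, $\int'$ denotes the integral with the position of the first charge fixed.

\begin{lemma}\label{LEM:V}
There are $j_0=j_0(\dl,C_0)$ and signed measures $\kk_s=\sum_{j\le j_0}\kk_s^j$, $K\le s\le M$, with the following properties. The measure $\kk^j_s$ lives on configurations of $j$ charges at time $0$, and is invariant under translations and under $q\mapsto-q$. For every fixed $C$,
\begin{equation}\label{size}
\int'w_s(q)\,\varpi_s(q)\,e^{C(s\diam q)^{1/3}}\,|\kk_s^j|(dq)\les s^{2-\frac j2}(\log M)^{j-1}.
\end{equation}
Let $V_s(X)=\int e^{iq(X)}\kk_s(dq)$ and $\mathcal M=\int_K^M\jb{\nb V_s(X_s),dX_s}$, and define probability measures
\[
\PP^\circ\propto e^{V_K(X_K)}\PP,\qquad\wt\PP=e^{\mathcal M-\frac12[\mathcal M]}\,\PP^\circ,
\]
where $[\mathcal M]$ is the quadratic variation. Then $\frac12\le d\QQ/d\wt\PP\le2$ for large $M$.
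\end{lemma}

\begin{proof}
Write $[U,U']_r=\jb{\nb U,\dot\G_r(0)\nb U'}$. Define $V_s^1(X_s)=\E[V(X_M)|\F_s]$ and
\[
V_s^j(X_s)=\frac12\sum_{a+b=j}\int_s^M\E\big[[V_r^a,V_r^b]_r(X_r)\,\big|\,\F_s\big]\frac{dr}r,
\]
and let $\kk_s^j$ be the coefficient measure of $V_s^j$. The density of $\kk_s^1$ is $O(M^{3/2}(s/M)^\al)$, which gives \eqref{size} for $j=1$.

The bracket joins $q$ and $q'$ with the factor $-\dot\G_r(q,q')$, which is bounded by
\[
Cw_r(q)w_r(q')\sum_{i,l}e^{-c(r|x_i-x_l'|)^{1/2}}.
\]
Since $\varpi_r(q+q')\les\varpi_r(q)\varpi_r(q')$, the bracket satisfies \eqref{size} at scale $r$, even without the factor $w_r$. The conditional expectation multiplies the coefficient of $q$ by $e^{-\frac12\G_{s,r}(q,q)}\le1$. If $q$ is not neutral, this factor is $O((s/r)^\al\jb{r\diam q}^\al)$, because $\dot\G_{s'}(q,q)\ge(\dot\G_{s'}(0)-Cs'\diam q)_+$. In both cases,
\[
w_s\varpi_s\,e^{-\frac12\G_{s,r}(q,q)}\les\frac sr\,\jb{r\diam q}^{\al+2}\varpi_r.
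\]
Integration in $r$ proves \eqref{size} by induction.

By It\^o's formula and the definition of $V^j$, the difference between $V(X_M)$ and $V_K(X_K)+\mathcal M-\frac12[\mathcal M]$ is
\[
\frac12\sum_{\substack{a,b\le j_0\\a+b>j_0}}\int_K^M[V_s^a,V_s^b]_s\frac{ds}s.
\]
Its absolute value is $\lea R^2K^{2-j_0/2}$, which tends to $0$ if $j_0$ is large.
\end{proof}

Since $w_s\le w_s^\kappa\le(s/M)^\kappa\varpi_s$, we have
\begin{equation}\label{w2}
\int'w_s(q)^2\,|\kk_s|(dq)\les s^{\frac32}(s/M)^\kappa.
\end{equation}
The densities above do not involve $v$. Hence the norms $\|\cdot\|_j$ computed with $\QQ$ and with $\wt\PP$ are comparable. In Sections \ref{SEC:3} and \ref{SEC:4}, norms and inner products are computed with $\wt\PP$.

\begin{lemma}\label{LEM:exp}
Let $1\le n\les\log\log M$. For $i\le n$, let $q_i=\pm\dl_{z_i}$ with $t_i\in[0,1]$, and $s_i=M$. There is $m_0=O(n)$ such that, up to an error $O(M^{-4n})$,
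\begin{equation}\label{exp}
\wt\E\big[e^{i\sum_{i\le n}q_i(\Psi)}\big|\F_K\big]
=\sum_{m<m_0}\int e^{i\sum_iq_i(\varphi)-\frac12\sum_{i,j}\G_{ij}}
\prod_{i=n+1}^{n+m}\Big(-\sum_{j<i}\dot\G_{s_i}(q_j,q_i)\Big)\kk_{s_i}(dq_i)\frac{ds_i}{s_i}.
\end{equation}
Here $\G_{ij}=\G_{K,s_i\wedge s_j}(q_i,q_j)$, and the sums in the exponent on the right run over all $n+m$ indices. The integral is over $M>s_{n+1}>\dots>s_{n+m}>K$ and $\diam q_i\le s_i^{-1}(\log M)^{10}$.
\end{lemma}

\begin{proof}
By Girsanov's theorem and It\^o's formula,
\begin{align*}
\wt\E[e^{iq(\Psi_r)}|\F_K]&=e^{iq(\varphi)-\frac12\G_{K,r}(q,q)}\\
&\quad-\int_K^r\!\!\int\dot\G_s(q,q')\,e^{-\frac12\G_{s,r}(q,q)}\,
\wt\E[e^{i(q+q')(\Psi_s)}|\F_K]\,\kk_s(dq')\frac{ds}s.
\end{align*}
We iterate this identity $\lfloor(\log M)^2\rfloor$ times. By \eqref{ker1}, \eqref{ker3}, and \eqref{size}, the contribution to $\int|\dot\G_s(q_j,q_i)|\,|\kk_s|(dq_i)$ is $\les(s/M)^\kappa$ if $j\le n$ and $q_i$ is a single charge, and is $\lea s^{-1/2}$ in all other cases. Hence the $m$th term and the $m$th remainder have total mass at most $(Cn)^m/m!$, and the final remainder is negligible. By \eqref{size}, so are the configurations that violate the diameter condition.

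It remains to bound the terms with $m\ge m_0$. Call $i>n$ exceptional if $q_i$ is a single charge, $s_i\ge M^{1/2}$, and $q_i$ is at distance at least $M^{-1/8}$ from all $q_j$ with $j<i$. By \eqref{ker3}, a step that is not exceptional has mass $\lea K^{-1/2}$. Thus the configurations with at least $m/3$ such steps contribute at most $K^{-m/7}$.

Otherwise, at least $m/3$ exceptional charges are at distance at least $\frac13M^{-1/8}$ from all other $q_j$ with $s_j\ge M^{1/4}$. By \eqref{ker1} and the positive definiteness of $\dot\G_s$, the scales $s\in[M^{1/4},M^{1/2}]$ alone then give $\sum_{i,j}\G_{ij}\ge\frac{\al m}6\log M-O(m)$. These configurations contribute at most $M^{-m/10}$. We conclude by taking $m_0=\lceil30n/\dl\rceil$.
\end{proof}

\section{Pairing of charges}\label{SEC:3}

\subsection{Statement}

Let $a,b$ be real functions on $\T_R^2$ with Fourier support in $\{|\xi|\le K/2\}$. We assume that they are bounded in $W^{4,1}$ uniformly in $M$, and negligible outside a fixed disc. Put
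\begin{equation}\label{f}
\zeta_0=\jb{u,a}+\jb{v,b},\qquad f=e^{i\zeta_0}.
\end{equation}
For a weight $W$ on $\{1\ge t_1>\dots>t_k>0\}$, define
\begin{equation}\label{Ik}
I_k[W]=\Big(-\frac g2\Big)^k\sum_{\s\in\{\pm1\}^k}\int W(t_1,\dots,t_k)\,
e^{i\zeta}\prod_{j=1}^k\s_jh_j(z_j)\,dz_j,
\end{equation}
where
\[
\zeta=\zeta_0+\sum_{j\le k}\s_j\Psi(z_j),\qquad h_j(z)=b(x)+\sum_{i<j}\s_iG(z_i-z).
\]
We write $I_k[W]\overline{I_{k'}[W']}$ as an integral over two \emph{copies} of the variables, the second one being primed. Let $\I(\vt)$ be this integral with the extra factor $e^{-\vt\OO}$, where $\OO=\jb{\nb_v\zeta,\nb_v\zeta'}$. By Mehler's formula,
\begin{equation}\label{Mehler}
\wt\E[\I(\vt)]=\big((1-\vt)^\NN I_k[W],I_{k'}[W']\big).
\end{equation}

We apply Lemma \ref{LEM:exp} to $e^{i(\zeta-\zeta')}$. The indices $i\le n=k+k'$ are called \emph{dynamic vertices}; their charges are $\s_j$ in the first copy and $-\s_j'$ in the second. The other indices are called \emph{static vertices}. Let $Q_i$ be the total charge of $q_i$, and $z_i$ the position of its first charge. When comparing scales, we round them to powers of two.

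For each pair of vertices, we insert a smooth radial dyadic partition of unity in $z_i-z_j$, indexed by $r_{ij}\in[(s_i\wedge s_j)^{-1},1]$. Thus $|z_i-z_j|\sim r_{ij}$, except that the smallest and the largest values of $r_{ij}$ also cover all smaller and all larger distances. We call $(r_{ij})$ a \emph{sector}, and we denote by $\psi$ the sum of the cutoffs with $r\le r_0$. A sector and the charges determine the following objects.

\begin{itemize}
\item A vertex is \emph{active} at the dyadic scale $\ell\in[M^{-1},\frac12]$ if $s_i^{-1}\le\ell$. The \emph{clusters} at scale $\ell$ are the connected components of the active vertices for the edges $r_{ij}\le\ell$.
\item The clusters at all scales, together with the singletons, form a nested family. We group the vertices according to the smallest neutral member of this family that contains them. The groups are called \emph{molecules}, and they are neutral. The vertices that lie in no neutral member form one further group.
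\item The \emph{scale} $r_S$ of a molecule $S$ is the first scale at which its defining cluster appears, or $s_i^{-1}$ if $S=\{i\}$. A molecule is \emph{pure} if it does not meet both copies.
\item A \emph{tight pair} is a neutral cluster at some scale $\ell\le r_0$ that consists of two dynamic vertices.
\end{itemize}
A \emph{flip} reverses all charges in one molecule. It changes none of these objects.

\begin{proposition}\label{PROP:pair}
There is $C_1=C_1(\be)$ such that the following holds. Let $k,k'\les\log\log M$, $|W|,|W'|\le1$, and $T\in[\tau,1]$. Suppose that $p$ dynamic vertices are designated as \emph{early} and that, on the support of $W$, the early vertices have times at most $T$, while $t_j-t_{j+1}>M^{-1/2}$ unless both $j$ and $j+1$ are early. Suppose the same for $W'$. Then, on $\Omega_0$ and for complex $|\vt|\le2\Ld^{-1/2}$, we have
\begin{equation}\label{P1}
\big|\wt\E[\I(\vt)|\F_K]\big|\lea(K^{C_1}T^{\frac12})^p.
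\end{equation}

Let $\mathfrak C$ be a flip-invariant set of sectors and signs for the dynamic vertices. Suppose that it contains all those, compatible with the weights, for which every vertex lies in a tight pair. Let $\I_{\mathfrak C}$ be the corresponding part of $\I$. Then
\begin{equation}\label{P2}
\big|\wt\E[\I(\vt)|\F_K]-\E^\circ[\I_{\mathfrak C}(\vt)|\F_K]\big|\les M^{-\frac\kappa{200}}(K^{C_1}T^{\frac12})^p.
\end{equation}
Both bounds remain true if $\I$ is first restricted to any set of sectors for the dynamic vertices.
\end{proposition}

We take $\dl$ so small that $K^{C_1}\le M^{\kappa/10^4}$. By Cauchy's formula, the proposition also controls derivatives in $\vt$, with logarithmic losses. In view of \eqref{Mehler}, it thus applies with powers of $\NN$ inserted. The complement of $\Omega_0$ always makes a negligible contribution.

\subsection{Proof of Proposition \ref{PROP:pair}}

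The coefficients in $\I$ have total mass at most $M^{2n}$, so the error in Lemma \ref{LEM:exp} is acceptable. The term $m=0$ in \eqref{exp} is the conditional expectation under $\PP^\circ$. There are $O(\log\log M)$ vertices and hence $\lea1$ sectors. Fix $m$, the scales $s_i$, a sector, and the charges up to flips. Let $U$ be the number of vertices, dynamic or static, that are not in tight pairs. It suffices to bound the sum over the flips by
\begin{equation}\label{goal}
\lea K^{C_1(p+U)}\,T^{\frac p2}M^{-\frac{\kappa U}{100}}.
\end{equation}

By the decay of $b$, $G$, and $\dot\G_s$, all vertices lie in $\{|x|\le\log M\}$, up to a negligible error. We may therefore multiply $\varphi$ by a smooth cutoff to a disc of twice this radius. We fix the times and the shapes of the static configurations, and we first estimate the spatial integral. We use the Wiener algebra norm $\|\cdot\|_\WA$, the sum of the absolute values of the Fourier coefficients.

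\smallskip\noindent
\textbf{Step 1: Coulomb factors.}
Apart from the constant $e^{-\vt\|b\|^2_{L^2}}$, the factor $e^{-\vt\OO}$ has two effects. It adds $\pm i\vt\be D(t)b$ to $\varphi$, with a sign depending on the copy. For dynamic vertices in different copies, it also replaces $\G_{ij}$ by $\wt\G_{ij}=\G_{ij}-\vt Q_iQ_j\D(z_i,z_j)$. For all other $i,j$, put $\wt\G_{ij}=\G_{ij}$. Let $\psi_r$ be the sector cutoff with $r=r_{ij}$. We claim that
\begin{equation}\label{Wiener}
\|\psi_r\,e^{\theta\wt\G_{ij}}\|_\WA\lea\min(1,Kr)^{-2\al\theta Q_iQ_j}\qquad\text{for }\theta\in[-1,1].
\end{equation}

Since $\|\vt\D\|_\WA\les\sqrt{\log M}$, we may assume $\vt=0$. Put $\Upsilon=e^{\sqrt{\log M}}$ and write $\G_{ij}=\G'+\G''$, where $\G''$ collects the scales $s>\Upsilon/r$. By \eqref{ker2}, $\psi_re^{\theta\G'}$ obeys \eqref{Wiener} in $L^\infty$. If $\G'\ne0$, it is supported in a disc of radius $O(r)$, and each derivative costs $O(\Upsilon/r)$. The inequality $\|F\|_\WA^2\les\|F\|_{L^2}\|F\|_{H^2}$ shows that it obeys \eqref{Wiener} in $\WA$.

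Next, $\|\G''\|_\WA\les\log M$, while $|\G''|\les\Upsilon^{-1/2}$ on the support of $\psi_r$ by \eqref{ker1}. Expand $e^{\theta\G''}$ to order $C\sqrt{\log M}$. The Taylor polynomial has Wiener norm $\lea1$. If $C$ is large, the remainder and its first two derivatives are smaller than any prescribed power of $M$ on the support of $\psi_r$. This proves \eqref{Wiener}.

Up to a factor $O(\log\log M)$, $r_{ij}$ is the first scale at which $i$ and $j$ share a cluster, or $1$ if they never do. In any cluster, at most one group has non-zero total charge: the other groups that meet the cluster are molecules contained in it. For distinct groups $S,S'$, the powers in \eqref{Wiener} therefore cancel scale by scale. Thus, after multiplication by the sector cutoffs,
\begin{equation}\label{SS}
\|e^{\theta\G_{SS'}}\|_\WA\lea1,\qquad\text{where }\G_{SS'}=\sum_{i\in S,\,j\in S'}\wt\G_{ij}.
\end{equation}
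For the same reason, the product of the bounds for the factors $e^{-\wt\G_{ij}}$ inside the groups and for the factors $e^{-\G_{ii}/2}$ is
\begin{equation}\label{Coul}
\lea\prod_{\ell\le1/K}\prod_A2^{-\al Q_A^2}\le K^{\al U}\prod_{\ell}\prod_A2^{-\al\ind_{Q_A\ne0}}.
\end{equation}
Here $A$ runs over the clusters at scale $\ell$, and $Q_A$ is the total charge of $A$. We used that there are at most $U$ charged clusters at any scale $\ell\ge r_0$.

\smallskip\noindent
\textbf{Step 2: links and parity.}
Each vertex $i$ carries a linear factor: $\s_ih_i(z_i)$ if it is dynamic, and $\sum_{j<i}\dot\G_{s_i}(q_j,q_i)$ if it is static. We split this factor according to the group of the other vertex, and we decompose $G$ into dyadic frequencies $L\ge1$. Each resulting factor is called a \emph{link}. Its \emph{tail} is $i$, and its \emph{head} is a sum over one group. A static link has frequency $L=s_i$. The term $b(x_i)$ is a dynamic link of frequency $1$, whose head is an auxiliary root at $x=0$.

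For distinct groups, we write
\[
e^{-\G_{SS'}}=\cosh\G_{SS'}-\G_{SS'}\cdot\frac12\int_{-1}^1e^{\theta\G_{SS'}}d\theta
\]
and decompose the prefactor $\G_{SS'}$ into dyadic frequencies. These pieces are the \emph{Coulomb links}. For each molecule $S$, we write $e^{i\sum_{j\in S}q_j(\varphi)}=\cos+i\sin$, and we regard the sine as a \emph{background link} of frequency $1$ from $S$ to the root.

Altogether there are $\lea1$ terms. Flipping a molecule multiplies a term by $-1$ for each end of a link in that molecule. After summing over the flips, we may thus assume that
\begin{equation}\label{parity}
\text{every molecule carries an even number of ends.}
\end{equation}

Apart from the background links, the kernel $H$ of a link of frequency $L$ satisfies
\begin{equation}\label{link}
\|H\|_\WA+L^2\|\widehat H\|_{L^\infty}\les
\begin{cases}L&\text{for a dynamic link},\\1&\text{for a static or Coulomb link},\end{cases}
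\end{equation}
where $\widehat H(\xi)=\int He^{-i\xi\cdot x}dx$. We choose the dyadic labels so that $L\le s_j$ at each vertex $j$ that a link involves.

\smallskip\noindent
\textbf{Step 3: gains from neutrality.}
Call an end \emph{soft} if it lies in a pure molecule $S$ and is not a tail. We claim that a soft end of a link of frequency $L$ gains a factor $\lea\min(1,Lr_S)$. We may assume $Lr_S\le(\log M)^{-20}$.

Consider first a link that is not a background link. The end is of the form $\sum_{j\in S}q_j(H)$, with the same kernel $H$ for all $j\in S$. Indeed, $s_j\ge r_S^{-1}\gg L$, so the cutoffs $s_j$ and the order of the static vertices play no role. Moreover, $G(z_j-z_i)$ vanishes for $t_j\le t_i$, and $\D(z_j,z_i)$ vanishes for $t_j=0$, so the missing terms of the sum are zero. The symbol of $H$ is Lipschitz in $t_j$ at scale $L^{-1}$. For a Coulomb link, the mixed derivative in the two times obeys the corresponding bound as well.

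Since $S$ is neutral, we may subtract the value of $H$ at a fixed vertex $j_*\in S$. We then expand in powers of $x_j-x_{j_*}$. After localization to the sector, a monomial of degree $d$ has Wiener norm at most $(r_S(\log M)^{11})^d$. The end becomes a convergent sum of ends attached to $j_*$. The new kernels satisfy \eqref{link}, and their coefficients have total Wiener norm $\lea Lr_S$. All ends that are not treated in this way are simply split into terms attached to single vertices.

On $\Omega_0$, the cosine and the sine of a molecule $S$ have Wiener norm $\lea K^{C|S|}$, with $C$ absolute. The same holds for the phase of the remaining group. If $S$ is pure, the identity $\sin x=\frac x2\int_{-1}^1e^{i\theta x}d\theta$ gives the additional factor $r_S$, which proves the claim. If $S$ is a tight pair that meets both copies, the localized increment of the real field $\varphi$ has Wiener norm $\lea K^Cr_0$, and so the cosine and the sine have norm $\lea1$. A tight pair within one copy consists of early vertices. The total cost of these factors is therefore $K^{C(p+U)}$.

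Finally, a neutral static vertex is a molecule by itself. By \eqref{parity}, it carries at least two ends. Each of them gains an additional factor $\lea w_{s_i}(q_i)$, since $|\widehat{q_i}(\xi)|\le|\xi|\,d(q_i)$. A charged static vertex has $w_{s_i}=1$. By \eqref{w2}, the integral over the shape of any static vertex thus costs $s_i^{3/2}(s_i/M)^\kappa$.

\smallskip\noindent
\textbf{Step 4: integration.}
Let $\mathcal T$ be a spanning tree of a multigraph on the vertices and the root. Then
\[
\Big|\int F(x)\prod_eH_e(x_{e_+}-x_{e_-})\,dx\Big|
\le\|F\|_\WA\prod_{e\in\mathcal T}\|\widehat{H_e}\|_{L^\infty}\prod_{e\notin\mathcal T}\|H_e\|_\WA.
\]
To see this, expand $F$ and the factors outside $\mathcal T$ in Fourier series, and use the differences along $\mathcal T$ as variables. As edges we take the links in \eqref{link}, with length $L^{-1}$, and the factors in \eqref{Wiener} with $r_{ij}\le\frac12$, with length $r_{ij}$. Each edge of $\mathcal T$ gains the square of its length over its Wiener bound. We choose $\mathcal T$ of minimal length.

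At scale $\ell$, call a link \emph{high} if $L^{-1}\le\ell$, and \emph{low} otherwise. A \emph{component} is a maximal union of clusters connected by high links. The number of edges of $\mathcal T$ of length at most $\ell$ is the number of active vertices minus the number of components.

Call a cluster at scale $\ell$ \emph{anchored} if it contains a static vertex, or if it contains an early vertex and $T\le\ell$. Otherwise, call it \emph{free}. Integrating the times along a minimal spanning tree in the same way, we find that the times compatible with the sector have measure
\[
\lea\prod_\ell2^{-(n-\#\{\text{free clusters at scale }\ell\})}.
\]

We now collect the powers of $2$ at each scale. Every active vertex loses $\frac32$, from $|g|\les M^{3/2}$ or from $s_i^{3/2}$, and gains $2$ from the spatial integration. A dynamic vertex also gains $1$ from the time integration, and loses $1$ if its link is high. For a component $B$, let $l_B$ be the number of tails of low dynamic links in $B$, and let $d_B$ be the number of soft ends of low links in $B$. By \eqref{SS} and \eqref{Coul}, the term is
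\begin{equation}\label{count}
\lea K^{C_1(p+U)}\prod_{i>n}\Big(\frac{s_i}M\Big)^\kappa\prod_\ell2^{-\mathfrak e(\ell)},
\end{equation}
where
\[
\mathfrak e(\ell)=\sum_B(l_B+d_B-2)+\sum_A\Big(\frac{|A|}2+\al\ind_{Q_A\ne0}-\ind_{A\text{ free}}\Big).
\]

\smallskip\noindent
\textbf{Step 5: power counting.}
The link of an active static vertex is high and leads to smaller indices. Hence every component $B$ contains a dynamic vertex. For each copy that meets $B$, consider the vertex of this copy in $B$ with the largest time. Since $G(t)=0$ for $t\le0$, its link leaves $B$, and so it is low. Thus $l_B\ge1$, and $l_B\ge2$ if $B$ meets both copies.

Suppose that $l_B=1$ and that all clusters in $B$ are neutral. Then $B$ is a union of pure molecules. A high link that has one end in $B$ has both ends in $B$. By \eqref{parity}, $B$ therefore carries an even number of ends of low links. Exactly one of these is a tail, and so $d_B\ge1$.

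Consequently, $l_B+d_B-2\ge0$ unless $B$ contains a charged cluster, in which case $l_B+d_B-2\ge-1$. This gives
\[
\mathfrak e(\ell)\ge\sum_A\mathfrak e_A,\qquad
\mathfrak e_A=\frac{|A|}2+(\al-1)\ind_{Q_A\ne0}-\ind_{A\text{ free}}.
\]
An anchored cluster has $\mathfrak e_A\ge|A|/2$, and a free neutral pair has $\mathfrak e_A=0$. Any other free cluster is charged or has at least four vertices, so that $\mathfrak e_A\ge\kappa|A|$.

Each early vertex therefore gains $T^{1/2}$ from the scales $\ell\ge T$. Each dynamic vertex outside the tight pairs gains $(Mr_0)^{-\kappa}=M^{-\kappa/100}$ from the scales $\ell\le r_0$. Each static vertex gains $s_i^{-1/2}(s_i/M)^\kappa\le M^{-\kappa}$. Hence \eqref{count} implies \eqref{goal}.
\qed

\section{Construction of the correctors}\label{SEC:4}

\begin{proposition}\label{PROP:cor}
Assume \eqref{hyp}, fix $\nu>0$, and let $f$ be as in \eqref{f}. There are smooth bounded observables $f^\sharp$ such that
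\[
\|f^\sharp-f\|_0+\big\|(\A-\nu\NN)f^\sharp-(\A_0-(\nu+\Si)\NN)f\big\|_{-1}\longrightarrow0.
\]
Moreover, for some fixed $C$, the norm of $\ind_{|x|\ge C}\nb_v\A f^\sharp$ in $L^2(\rho;L^2_x)$ is negligible.
\end{proposition}

\subsection{The expansion}

Let $\partial=\sum_j\partial_{t_j}$. We have $\A_0\Psi=\dt\Psi$, and $h_j(z_j)$ is invariant under a common translation of the times. Integration by parts in \eqref{Ik} thus gives
\[
\A_0I_k[W]=i(\A_0\zeta_0)I_k[W]-I_k[\partial W]-\GG I_{k-1}[W|_{t_k=0}].
\]
If $W_0=1$ and $W_k|_{t_k=0}=W_{k-1}$, then $f^\sharp=\sum_{k=0}^{\bar k}I_k[W_k]$ satisfies
\begin{equation}\label{tele}
\A f^\sharp=i(\A_0\zeta_0)f^\sharp-\sum_{k=1}^{\bar k}I_k[\partial W_k]+\GG I_{\bar k}[W_{\bar k}].
\end{equation}

Let $k_1=\lfloor\log\log M\rfloor$ and $\lambda_*=M^{\kappa/1000}$. Define
\[
\lambda_k=\ind_{k>k_1}\min\big(\exp(1.1^{k-k_1}),\lambda_*\big),\qquad
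c_k=(\nu+\Si)\,k\Ld\,(1+\lambda_k).
\]
Let $k_*$ be the first index with $\lambda_k=\lambda_*$, and let $\bar k=k_*+j_1$, where $j_1$ is a large constant. Then $\bar k\les\log\log M$.

Fix a smooth non-increasing function $\eta$ with $\eta=1$ on $[0,\frac12]$ and $\eta=0$ on $[1,\infty)$. With $\Dl_j=t_j-t_{j+1}$ for $j<k$ and $\Dl_k=t_k$, set $U_0=1$ and
\[
U_k=\eta(t_1)\prod_{j\le k}e^{-c_j\Dl_j}\prod_{j<k}\ind_{\Dl_j>M^{-1/2}}.
\]
For $k\ge0$ and $j\ge2$, define a weight in $k+j$ variables by
\[
U_{k,j}=U_{k+1}(t_1,\dots,t_{k+1})\,\ind_{t_{k+1}-t_{k+2}\le M^{-1/2}}\,\eta(t_{k+1}/\tau).
\]
The weights $W_m=U_m+\sum_{k\le m-2}U_{k,m-k}$ satisfy $W_m|_{t_m=0}=W_{m-1}$, and they define $f^\sharp$. Since the total time is at most $1$, the last assertion of Proposition \ref{PROP:cor} follows from the decay of the kernels outside the light cone.

\subsection{The paired configurations}

Let $k\ge1$, and consider two copies with the weight $U_k$. The gaps in time are much larger than $r_0$. Hence the only way to form tight pairs from all vertices is to have $\s'=\s$ and to pair $z_j$ with $z_j'$. Put $y_j=z_j-z_j'$.

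For $|y|\le2r_0$, a Riemann sum approximation gives
\begin{equation}\label{Riem}
e^{-\G_{K,M}(0)+\G_{K,M}(y)}=\J(My)\big(1+O(M^{-1/2})\big).
\end{equation}
By \eqref{ker4}, the covariances between different pairs are $O(M^{-1/5})$. Therefore
\begin{equation}\label{prodJ}
\big|\E^\circ[e^{i(\zeta-\zeta')}|\F_K]\big|\le2\prod_{j\le k}\J(My_j).
\end{equation}
Set
\[
\X=1+\sum_{j\le k}\big(\log\Dl_j^{-1}+\log\jb{My_j}\big).
\]
By \eqref{ker2} and \eqref{DD}, each diagonal term in the following inner products is $\Ld+O(\X)$, and each other term is $O(\X)$:
\begin{equation}\label{hnorm}
\OO=k\Ld+O(k^2\X),\qquad\|h_j(t_j)\|_{L^2}^2=(j-1)\Ld+O(k^2\X).
\end{equation}
The same holds for $h_j'$. Similarly, for $h=h_{k+1}$, $t\le\tau\le t_k/2$, and $0\le y_0\le t$,
\begin{equation}\label{hh}
\int h(z)h(z-y)\,dx=k\Ld+O\big(k^2(\X+\log\jb{My})\big).
\end{equation}
Let $\overline U_k$ be $U_k$ with $\eta$ replaced by $\ind_{[0,1]}$, and define a measure on the triples $(\s,z,z')$ by
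\[
d\mathfrak m_k=\Big(\frac g2\Big)^{2k}\,\overline U_k(t)\overline U_k(t')
\prod_{j\le k}|h_j(z_j)h_j'(z_j')|\,\psi(y_j)\J(My_j)\,dz_jdz_j'.
\]

\begin{lemma}\label{LEM:mass}
Fix $\theta_0\in(\frac\Si{\nu+\Si},1)$. For $1\le k\le\bar k$, we have
\[
\int e^{\Ld^{-1/8}\X}d\mathfrak m_k\les\frac{\mathfrak w_k}\Ld,\qquad\text{where}\quad
\mathfrak w_k=\theta_0^k\prod_{j\le k}(1+\lambda_j)^{-\frac12}.
\]
Moreover, $\lambda_k^2\mathfrak w_k\les\theta_0^k$.
\end{lemma}

\begin{proof}
Fix the times and the $y_j$, and integrate $x_k,x_{k-1},\dots,x_1$ in this order by the Cauchy--Schwarz inequality. Since $h_1=b$, \eqref{hnorm} bounds the result by
\[
\|b\|_{L^2}^2(k-1)!\,\Ld^{k-1}e^{Ck^3\X/\Ld}.
\]
Put $\epsilon=2\Ld^{-1/8}$. For each $j$, the sum over $\s_j$ and the integral in $y_j$ give at most
\[
\frac{g^2}2\int_{\R^3}\J(My)\jb{My}^\epsilon dy=2\Si+o(1).
\]
Since $c_jr_0\le M^{-1/2}$, we have $\overline U_k(t')\le2\prod_je^{-c_j\Dl_j}$. The integral in $\Dl_j$ gives at most
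\[
\int_0^\infty e^{-2c_j\Dl}\Dl^{-\epsilon}d\Dl\le\frac{1+o(1)}{2(\nu+\Si)j\Ld}\,(1+\lambda_j)^{-\frac12}.
\]
Multiplying these bounds proves the first claim. For the second, we may assume $k\ge k_1+6$. Then $\log\lambda_{k-i}\ge1.1^{-i}\log\lambda_k$ for $0\le i\le5$, and $\sum_{i=0}^51.1^{-i}>4$.
\end{proof}

\subsection{The friction}

The friction comes from the term of $-\partial U_{k,2}$ in which the derivative falls on $\eta(t_{k+1}/\tau)$. Let $\pi_\tau(t)=-\tau^{-1}\eta'(t/\tau)$, a probability density on $[\frac\tau2,\tau]$. Given the first $k$ vertices, with $t_k>2\tau$ if $k\ge1$, put $h=h_{k+1}$ and
\[
Y(\Psi)=\frac{g^2}4\sum_{\s,\s'=\pm1}\s\s'\iint_{y_0>0}\pi_\tau(t)\psi(y)\,h(z)\big(h(z-y)+\s G(y)\big)
e^{i\s\Psi(z)+i\s'\Psi(z-y)}dz\,dy.
\]

\begin{lemma}\label{LEM:fric}
\textup{(i)} If $k=0$, then $Y(\Psi)+\Si\big(\|b\|_{L^2}^2+i\jb{v,b}\big)\to0$ in $L^2(\PP^\circ)$.

\smallskip\noindent
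\textup{(ii)} Let $1\le k\le\bar k$. Let $\hh$ be a deterministic real function such that, for times in $[0,\tau]$ and $|y|\le2r_0$,
\begin{equation}\label{shift}
|\hh|\les k\Ld^{\frac12},\qquad|\dl_y\hh|\le M^{-0.48},\qquad
\|\nb_{t,x}\hh(t)\|_{L^2}\les k\X\Ld^{\frac14}.
\end{equation}
Then $\|Y(\Psi+i\hh)+\Si k\Ld\|_{L^2(\PP^\circ)}\les k^2\big(o(\Ld)+\X\Ld^{3/4}\big)$, uniformly in $k$.
\end{lemma}

\begin{proof}
In case (i), put $\hh=0$. Conditionally on $X_K$, we have $\Psi=\varphi_0+\Psi^\circ$, where $\varphi_0=\cos(t\omega)X_K$ and $\Psi^\circ$ is a centered Gaussian field. The covariance of $\Psi^\circ$ is $\G_{K,M}$ plus the smooth kernel of $\be^2\P_K^2D(t)D(t')$. Thus $\E^\circ[e^{i\dl_y\Psi^\circ}]$ is also given by the right-hand side of \eqref{Riem}. By Lemma \ref{LEM:subG}, for deterministic $F$,
\begin{equation}\label{lin}
\|\jb{F,\dl_y\Psi^\circ(t)}\|_{L^2(\PP^\circ)}+\|\jb{F,\dl_y\varphi_0(t)}\|_{L^2(\PP^\circ)}\les|y|\,\|F\|_{L^2}.
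\end{equation}
Let $\phi=\dl_y(\varphi_0+i\hh)$. We may assume $\|\varphi_0\|_{C^4}\le K^5$, so that $|\phi|\les M^{-0.48}$. We also have $\|h(t)\|_{L^1\cap L^2}\lea1$ and
\begin{equation}\label{amp}
g^2\!\int\psi\les M^{0.03},\qquad g^2\!\int\psi|G|\les M^{1.02},\qquad
g^2\!\int\psi(y)|G(y)|\,|y|\,\J(My)\,dy\les1.
\end{equation}

\smallskip\noindent
\emph{Equal signs.} Consider the terms with $\s'=\s$. The shift $\hh$ contributes a factor $\lea1$. Keeping only the variance from the scales $s\le r_0^{-1}$, we bound the Gaussian factor in the second moment by $C\jb{(z-z')/r_0}^{-8\al}+C(Kr_0)^{8\al}$. By Schur's test and \eqref{amp}, the second moment is
\[
\lea M^{2.04}\big(\tau^{-1}r_0^3+(Kr_0)^{8\al}\big)+M^{0.06}\tau^{-1}r_0\les M^{-1/2}.
\]

\smallskip\noindent
\emph{Opposite signs.} The remaining terms equal
\begin{equation}\label{opp}
-\frac{g^2}2\iint_{y_0>0}\pi_\tau\psi\,h(z)
\Big(h(z-y)\cos(\dl_y\Psi^\circ+\phi)+iG(y)\sin(\dl_y\Psi^\circ+\phi)\Big)dz\,dy.
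\end{equation}
Let $\mathcal C$ be the covariance of $\dl_y\Psi^\circ(z)$ and $\dl_{\bar y}\Psi^\circ(z')$, where $|y|,|\bar y|\le2r_0$. By \eqref{ker4} and Plancherel's identity,
\[
|\mathcal C|\lea\jb{(t-t')/r_0}^{-\frac12},\qquad\int|\mathcal C|^2dx\les r_0^2.
\]
The projections of $e^{\pm i\dl_y\Psi^\circ(z)}$ and $e^{\pm i\dl_{\bar y}\Psi^\circ(z')}$ onto the chaoses of order at least $d$ have covariance at most $|\mathcal C|^d$ in absolute value. Hence the cosine term in \eqref{opp} has conditional variance $\lea M^{0.06}(r_0/\tau)^{1/2}$. In the sine term, the even chaoses carry the factor $\sin\phi$. Its chaoses of order at least two thus have variance
\[
\lea M^{2.04}\tau^{-1}\big(r_0^{5/2}+M^{-0.96}r_0^2\big).
\]
Both variances are $O(M^{-1/3})$.

It remains to consider the mean of the cosine term, and the chaoses of order $0$ and $1$ of the sine term. Note that $\frac{g^2}2\int_{y_0>0}\psi(y)\J(My)\,dy\to\Si$. By \eqref{hh}, the mean of the cosine term is $-\Si k\Ld+O\big(k^2(o(\Ld)+\X)\big)$ if $k\ge1$. It tends to $-\Si\|b\|_{L^2}^2$ if $k=0$. In the sine term, we use
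\[
\sin\phi=\dl_y\varphi_0+O\big(|\dl_y\hh|+(K^5r_0)^3\big),\qquad\cos\phi=1+o(1).
\]
By \eqref{shift}, \eqref{lin}, and \eqref{amp}, its chaoses of order $0$ and $1$ have norm
\[
\les\sup_{t\le\tau}\|h(t)\|_{L^2}\Big(1+\sup_{t\le\tau}\|\nb_{t,x}\hh(t)\|_{L^2}\Big)+o(1)\les k^2\X\Ld^{\frac34}
\]
for $k\ge1$. This proves (ii).

For $k=0$, the same bounds show that the sine term is
\[
-\frac{ig^2}2\iint_{y_0>0}\pi_\tau(t)\psi(y)G(y)\J(My)\jb{b,\dl_y\Psi(t)}\,dt\,dy+o(1).
\]
In $L^2(\PP^\circ)$, we have $\jb{b,\dl_y\Psi(t)}=\be y_0\jb{v,b}+y'\cdot\jb{b,\nb\Psi(0)}+O(\tau|y|)$. The second term is odd in $y'$ and drops out. By \eqref{J}, $\be M^{-1}G(y/M)\to-\partial_{y_0}\log\J(y)$ locally uniformly on $\{y_0>0\}$. The part $|My|\ge A$ of the last integral in \eqref{amp} is $O(A^{3-2\al})$. Therefore
\[
\frac{\be g^2}2\int_{y_0>0}\psi(y)G(y)\J(My)\,y_0\,dy
\longrightarrow-\frac\Si{2c_\be}\int_{y_0>0}y_0\,\partial_{y_0}\J\,dy=\Si.
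\]
This proves (i).
\end{proof}

\subsection{Proof of Proposition \ref{PROP:cor}}

Below, $c>0$ denotes a small constant. Errors of size $M^{-c}$ can be summed over all indices $k,j\le\bar k$.

For an observable $F$, let $\Phi_F(\vt)=((1-\vt)^\NN F,F)$. This function is non-increasing on $[0,1]$, and its integral is $\|F\|_{-1}^2$. Hence
\begin{equation}\label{Hm1}
\Phi_F(\vt)\le Be^{-\vt\Ld}+B'\ \text{ on }[0,\Ld^{-\frac12}]
\quad\Longrightarrow\quad\|F\|_{-1}^2\les\Ld^{-1}B+B'.
\end{equation}

\smallskip\noindent
\textbf{Step 1: the weights $U_k$.}
Let $k\ge1$ and $F_k=I_k[U_k]$. By \eqref{P2}, \eqref{prodJ}, \eqref{hnorm}, and Lemma \ref{LEM:mass},
\[
\Phi_{F_k}(\vt)\les\int e^{-\vt\OO}d\mathfrak m_k+M^{-\frac\kappa{200}}
\les\frac{\mathfrak w_k}\Ld e^{-\vt\Ld}+M^{-\frac\kappa{200}}
\]
for $0\le\vt\le\Ld^{-1/2}$. In particular, $\sum_{k\ge1}\|F_k\|_0\to0$. The same holds with $\eta'(t_1)$ in place of $\eta(t_1)$. It also holds for $(\A_0\zeta_0)F_k$, since the estimate is conditional on $\F_K$, and $\A_0\zeta_0$ is $\F_K$-measurable with bounded moments. By \eqref{Hm1},
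\begin{equation}\label{E1}
\sum_kk\Ld\lambda_k\|F_k\|_{-1}\les\sum_{k>k_1}k\,\theta_0^{k/2}+M^{-c}\to0.
\end{equation}

In \eqref{Mehler}, the operator $\NN$ acts as $-(1-\vt)\partial_\vt$. Replacing $F_k$ by $(\NN-k\Ld)F_k$ therefore multiplies $e^{-\vt\OO}$ by
\[
\big((1-\vt)\OO-k\Ld\big)^2+(1-\vt)\OO=O\big(k^4(\X^2+\Ld)\big).
\]
Lemma \ref{LEM:mass} and \eqref{Hm1} give
\begin{equation}\label{E2}
\sum_{k\ge1}\|(\NN-k\Ld)F_k\|_{-1}\to0.
\end{equation}

\smallskip\noindent
\textbf{Step 2: the weights $U_{k,j}$ and the last term.}
In $U_{k,j}$, the last $j$ vertices are early, with $T=\tau$. By \eqref{P1},
\[
\|I_{k+j}[U_{k,j}]\|_1+\|(\A_0\zeta_0)I_{k+j}[U_{k,j}]\|_0\lea(K^{C_1}\tau^{\frac12})^j\le M^{-c}.
\]
Since $|\partial U_{k,j}|\les\tau^{-1}$, we also have $\|I_{k+j}[\partial U_{k,j}]\|_0\le M^{-c}$ for $j\ge3$. For $j=2$, the same applies to the region $t_k\le2\tau$, where each copy has three early vertices. Outside this region, $-\partial U_{k,2}$ differs by $O(c_{k+1})$ from
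\[
\wt U_k=U_k\,\ind_{t_k>2\tau}\,\pi_\tau(t_{k+1})\,\ind_{t_{k+1}-t_{k+2}\le M^{-1/2}},
\]
where the first indicator is omitted for $k=0$. Since $c_{k+1}\lea\lambda_*$, \eqref{P1} gives
\[
\|I_{k+2}[\partial U_{k,2}+\wt U_k]\|_0\le M^{-c}.
\]

In each summand of $W_{\bar k}$, the vertices with index larger than $k_*$ have times at most $T=\lambda_*^{-1/2}$, outside a set on which the weight is negligible. We designate them as early, together with the last $j$ vertices of $U_{k,j}$. Since $|\GG F|\les|g|R\,\|\nb_vF\|_{L^2}$, we obtain
\[
\|\GG I_{\bar k}[W_{\bar k}]\|_0\lea|g|R\,(K^{C_1}\lambda_*^{-1/4})^{j_1}\le M^{-c}
\]
if $j_1$ is large.

Now $-\partial U_k=c_kU_k$, up to the term with $\eta'(t_1)$. We insert the estimates above into \eqref{tele} and use \eqref{E1} and \eqref{E2}. Note that \eqref{E1} also controls $\Si k\Ld F_k$ for $k\ge\bar k-1$, and that by \eqref{P1} we may restrict $F_k$ to $t_k>2\tau$. It remains to prove that $\sum_{k\le\bar k-2}\|E_k\|_{-1}\to0$, where
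\[
E_0=I_2[\wt U_0]+\Si\NN f,\qquad
E_k=I_{k+2}[\wt U_k]+\Si k\Ld\,I_k[U_k\ind_{t_k>2\tau}]\quad(k\ge1).
\]

\smallskip\noindent
\textbf{Step 3: the last two vertices are close.}
Consider the part of $I_{k+2}[\wt U_k]$ with the factor $1-\psi(z_{k+1}-z_{k+2})$, and apply \eqref{P2} to its squared $L^2$ norm. The error is $\les\tau^{-2}M^{-\kappa/200}(K^{C_1}\tau^{1/2})^4\le M^{-c}$.

In the main term, the first $k$ vertices are paired as before. Each of the last two vertices is paired with one of the last two vertices of the other copy. By \eqref{ker4}, the Gaussian factor is still at most $C\prod_{j\le k}\J(My_j)$. The spatial integrals over the two new pairs are $\lea1$ by the Cauchy--Schwarz inequality, since $h$ and $G$ have $L^2_x$ norms $\lea1$. Their times range over a set of measure at most $\tau M^{-1/2}$. By Lemma \ref{LEM:mass}, the main term is
\[
\lea\tau^{-2}\,(g^2r_0^3)^2\,\tau M^{-\frac12}\le M^{-c}.
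\]
We may therefore insert the factor $\psi(z_{k+1}-z_{k+2})$. Then $E_k$, $k\ge1$, is the integral $I_k[U_k\ind_{t_k>2\tau}]$ with the extra factor $Y(\Psi)+\Si k\Ld$, and
\[
E_0=\big(Y(\Psi)+\Si(\|b\|_{L^2}^2+i\jb{v,b})\big)f.
\]

\smallskip\noindent
\textbf{Step 4: conclusion.}
We expand $\Phi_{E_k}$ into four terms and apply \eqref{P2} to each. For $\mathfrak C$, we require only that $\s_j=\s_j'$ and that the sector scale of $z_j-z_j'$ is at most $r_0$, for all $j\le k$. The errors are $O(M^{-c})$.

For $k=0$, we take $\vt=0$. As $\jb{v,b}$ is $\F_K$-measurable, Lemma \ref{LEM:fric}\,(i) gives $\|E_0\|_0\to0$.

Let $k\ge1$ and $0\le\vt\le\Ld^{-1/2}$. Inserting the factor $e^{-\vt\OO}$ is equivalent to evaluating the second copy at $(u,v')$, where $v'$ is a white noise that has correlation $1-\vt$ with $v$. Let $\Psi'$ be the corresponding free wave. Let $Z=\zeta(u,v)-\zeta'(u,v')$, where $\zeta$, $\zeta'$, and $\OO$ now involve only the first $k$ vertices. Conditionally on $X_K$, all fields are Gaussian under $\PP^\circ$, and hence
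\[
\E^\circ\big[e^{iZ}F(\Psi,\Psi')\big|X_K\big]
=\E^\circ[e^{iZ}|X_K]\;\E^\circ\big[F(\Psi+i\hh,\Psi'+i\hh')\big|X_K\big]
\]
for superpositions $F$ of exponentials. Here $\hh$ and $\hh'$ are the conditional covariances of $Z$ with $\Psi$ and with $\Psi'$. By \eqref{prodJ}, the first factor is at most $2e^{-\vt\OO}\prod_j\J(My_j)$ in absolute value. We have
\[
\hh(z)=\sum_{j\le k}\s_j\E^\circ\big[\dl_{y_j}\Psi^\circ(z_j)\Psi^\circ(z)\big]
+\vt\Big(\be D(t)b(x)+\sum_{j\le k}\s_j\D(z_j',z)\Big).
\]
Since $t_j-t\ge\tau$, the first two bounds in \eqref{shift} follow from \eqref{ker2}, \eqref{ker4}, and \eqref{DD}. The conditional variance of $Z$ is $O(\X+\vt k^2\Ld)$. The third bound then follows from \eqref{lin} and the Cauchy--Schwarz inequality. The same holds for $\hh'$.

By the Cauchy--Schwarz inequality and Lemmas \ref{LEM:fric}\,(ii) and \ref{LEM:mass},
\begin{align*}
\Phi_{E_k}(\vt)&\les k^4\int e^{-\vt\OO}\big(o(\Ld^2)+\X^2\Ld^{\frac32}\big)d\mathfrak m_k+M^{-c}\\
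&\les o(\Ld)\,k^4\theta_0^k\,e^{-\vt\Ld}+M^{-c}.
\end{align*}
Now \eqref{Hm1} gives $\sum_{k\ge1}\|E_k\|_{-1}\to0$.
\qed

\section{Proofs of the main results}\label{SEC:5}

Write $\vec u_N=(u_N,\dt u_N)$. By Lemma \ref{LEM:subG} and stationarity, $u_N$ is bounded in
\[
L^p\big(\Omega;L^p([0,T];H^{-\eps/2})\cap W^{1,p}([0,T];H^{-2})\big)
\]
for every finite $p$. By interpolation and compact embedding, $u_N$ is tight in $C([0,T];H^{-\eps})$, with bounded moments of all orders.

The process $\vec u_N$ and its time reversal have the generators $\pm R\A-\NN$. Adding the forward and backward Dynkin martingales, as in \cite{KLO}, shows that $\int_0^t\NN F(\vec u_N)\,ds$ has $L^2(\Omega)$ norm $\les\sqrt t\,\|F\|_1$. Writing $E=(1+\NN)F$, we obtain the first of the bounds
\begin{equation}\label{KV}
\Big\|\int_0^tE(\vec u_N)\,ds\Big\|_{L^2(\Omega)}\les_T\|E\|_{-1},\qquad
\Big\|\int_0^t\A F(\vec u_N)\,ds\Big\|_{L^2(\Omega)}\les_TR^{-1}\|F\|_1
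\end{equation}
for $t\le T$. The second follows from $R\A=(R\A-\NN)+\NN$ and Dynkin's formula.

\begin{proof}[Proof of Theorem \ref{THM:1}]
We take $R=\Si_N\sim N^{2\al-3}$, so that $M\sim N^{4-2\al}$. Since $\frac32<\al<2$, we have $R\to\infty$, and \eqref{hyp} holds with $\Si=1$.

Fix $b_0\in C_c^\infty(\R^2)$ with $\int b_0=1$, and let $b=\P_{K/2}b_0$. Fix $\nu,\epsilon\in(0,1)$ and put $F=\epsilon^{-1}\sin(\epsilon\jb{v,b})$. Taking imaginary parts in Proposition \ref{PROP:cor}, we obtain a real observable $F^\sharp$ with $\|F^\sharp-F\|_0\to0$ and
\begin{equation}\label{Fs}
(\A-\nu\NN)F^\sharp=\A_0F-(1+\nu)\NN F+o(1)\qquad\text{in }\|\cdot\|_{-1}.
\end{equation}
The norms $\|F\|_0$, $\|\A_0F\|_0$, and $\|\NN F\|_0$ are bounded uniformly in $\epsilon$. Pairing \eqref{Fs} with $F^\sharp$ in $L^2(\rho)$ and using the antisymmetry of $\A$, we get
\[
\limsup_{N\to\infty}\nu\|F^\sharp\|_1^2\le C,
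\]
where $C$ is independent of $\nu$ and $\epsilon$.

The operators $\A$ and $\A_0$ reverse the parity in $v$, while $\NN$ preserves it. Let $H$ be the part of $F^\sharp$ that is even in $v$. Since $F$ is odd, $\|H\|_0\to0$. We take the odd part of \eqref{Fs} and use $\|\NN F-\jb{v,b}\|_0\les\epsilon^2$. This shows that
\[
E=\jb{v,b}+\A H\qquad\text{satisfies}\qquad
\limsup_{N\to\infty}\|E\|_{-1}\le C(\sqrt\nu+\epsilon^2).
\]

We now average over translations. Fix $n\in\Z^2$ and let $e(x)=(2\pi R)^{-1}e^{in\cdot x/R}$. Denote the translates of $E$ and $H$ by $E_x$ and $H_x$, and put
\[
\mathbf E=\int_{\T_R^2}e(x)E_x\,dx,\qquad\mathbf H=\int_{\T_R^2}e(x)H_x\,dx.
\]
Then
\begin{equation}\label{avg}
(1+o(1))\jb{v,e}=\mathbf E-\A\mathbf H,
\end{equation}
where the $o(1)$ is deterministic, and $\jb{v,e}$ is a Fourier coefficient of $\dt u_N$ in the original variables.

By the last assertion of Proposition \ref{PROP:cor} and the Gaussian Poincar\'e inequality, $E$ differs negligibly from its conditional expectation given $u$ and the restriction of $v$ to a fixed disc. This conditional expectation is odd in $v$. Since $v$ is a white noise independent of $u$, its translates with disjoint discs are orthogonal for $\|\cdot\|_{-1}$. As $\|e\|_{L^2}=1$, Schur's test gives
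\[
\|\mathbf E\|_{-1}\les\|E\|_{-1}+o(1).
\]
By \eqref{Ik} and the decay of the kernels, $\nb_vH$ is also negligible outside a fixed disc. Hence
\[
\|\mathbf H\|_1\les R\|H\|_0+\|H\|_1+o(1)=o(R).
\]
By \eqref{KV} and \eqref{avg}, for each $t\le T$ and each $n\in\Z^2$,
\[
\limsup_{N\to\infty}\|\widehat u_N(t,n)-\widehat u_N(0,n)\|_{L^2(\Omega)}\les_T\sqrt\nu+\epsilon^2.
\]
The left-hand side does not depend on $\nu$ or $\epsilon$, and so it vanishes. Together with the tightness and the moment bounds above, this proves the first assertion of the theorem.

Suppose that a subsequence of $\vec u_N$ converges in law in $C([0,T];H^s\times H^{s-1})$. The zeroth Fourier coefficient of the limiting velocity is then continuous, and its integral over every interval vanishes. It is therefore identically zero. This is impossible, since at time $0$ it is a non-degenerate Gaussian random variable.
\end{proof}

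\begin{proof}[Proof of Theorem \ref{THM:2}]
We take $R=1$, $M=N$, and $\nu=1$. Let $P_t^N$ and $P_t$ be the Markov semigroups of \eqref{SGN} and \eqref{OU}. The generator of $P_t$ is $\LL=\A_0-(1+\Si)\NN$. Let $f$ be as in \eqref{f}, with fixed trigonometric polynomials $a$ and $b$. Dynkin's formula for $f^\sharp$, Proposition \ref{PROP:cor}, and \eqref{KV} give
\begin{equation}\label{mp}
\sup_{t\le T}\Big\|P_t^Nf-f-\int_0^tP_s^N\LL f\,ds\Big\|_0\to0.
\end{equation}

The function $P_tf$ is a constant multiple of a function of the same form, with the same Fourier modes. By Lemma \ref{LEM:subG}, the map $t\mapsto P_tf$ is smooth with values in $L^2(\vec\rho_N)$, uniformly in $N$. By \eqref{mp}, $\|(P_s^N-1)f\|_0\les s+o(1)$. Approximating $\LL P_tf$ by difference quotients, we deduce that
\[
\lim_{s_0\to0}\limsup_{N\to\infty}\sup_{s\le s_0,\,t\le T}\|(P_s^N-1)\LL P_tf\|_0=0.
\]
Let $t_j=jt/J$ and $f_j=P_{t-t_j}f$. By \eqref{mp}, in $L^2(\vec\rho_N)$,
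\[
P^N_{t_{j+1}}f_{j+1}-P^N_{t_j}f_j=P^N_{t_j}\int_0^{t/J}(P_s^N-1)\LL f_{j+1}\,ds+O(J^{-2})+o(1).
\]
We sum over $j$, and let first $N$ and then $J$ tend to infinity. This yields
\begin{equation}\label{sg}
\|P_t^Nf-P_tf\|_{L^2(\vec\rho_N)}\to0.
\end{equation}

In particular, $\int f\,d\vec\rho_N=\int P_tf\,d\vec\rho_N+o(1)$. By Lemma \ref{LEM:subG}, $P_tf$ converges as $t\to\infty$ to the constant $\int f\,d(\mu_1\otimes\mu_0)$ in $L^2(\vec\rho_N)$, uniformly in $N$. Hence $\vec\rho_N$ converges weakly to $\mu_1\otimes\mu_0$. The Markov property and \eqref{sg} now give the convergence of the finite-dimensional distributions of $\vec u_N$. The tightness of $u_N$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BRV} B.~Bonnefont, H.~Rajam\"aki, V.~Vargas,
\emph{Probabilistic ultraviolet renormalization of the two-dimensional Sine-Gordon model}, arXiv:2610.32927.

\bibitem{BK} D.~Brydges, T.~Kennedy,
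\emph{Mayer expansions and the Hamilton--Jacobi equation}, J. Stat. Phys. 48 (1987), 19--49.

\bibitem{CGT} G.~Cannizzaro, M.~Gubinelli, F.~Toninelli,
\emph{Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$}, Comm. Math. Phys. 405 (2024).

\bibitem{CHS} A.~Chandra, M.~Hairer, H.~Shen,
\emph{The dynamical sine-Gordon model in the full subcritical regime}, arXiv:1808.02594.

\bibitem{EY} L.~Erd\H os, H.-T.~Yau,
\emph{Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation}, Comm. Pure Appl. Math. 53 (2000), 667--735.

\bibitem{FP} J.~Fr\"ohlich, Y.~M.~Park,
\emph{Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems}, Comm. Math. Phys. 59 (1978), 235--266.

\bibitem{GHOZ} M.~Gubinelli, M.~Hairer, T.~Oh, Y.~Zine,
\emph{A simple construction of the sine-Gordon model via stochastic quantization}, arXiv:2412.16404.

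\bibitem{Hairer} M.~Hairer,
\emph{Renormalisation in the presence of variance blowup}, Ann. Probab. 53 (2025).

\bibitem{HS} M.~Hairer, H.~Shen,
\emph{The dynamical sine-Gordon model}, Comm. Math. Phys. 341 (2016), 933--989.

\bibitem{KLO} T.~Komorowski, C.~Landim, S.~Olla,
\emph{Fluctuations in Markov processes}, Grundlehren Math. Wiss. 345, Springer, 2012.

\bibitem{LRV} H.~Lacoin, R.~Rhodes, V.~Vargas,
\emph{A probabilistic approach of ultraviolet renormalization in the boundary Sine-Gordon model}, Probab. Theory Related Fields 185 (2023), 1--40.

\bibitem{LLLOT} G.~Li, J.~Li, S.~Liu, T.~Oh, N.~Tzvetkov,
\emph{Probabilistic well-posedness of dispersive PDEs beyond variance blowup II: quadratic nonlinear wave equation}, arXiv:2611.30936.

\bibitem{LLOT} G.~Li, J.~Li, T.~Oh, N.~Tzvetkov,
\emph{Probabilistic well-posedness of dispersive PDEs beyond variance blowup I: Benjamin--Bona--Mahony equation}, arXiv:2509.02344.

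\bibitem{LS} J.~Lukkarinen, H.~Spohn,
\emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011), 79--188.

\bibitem{NG} P.~Nozi\`eres, F.~Gallet,
\emph{The roughening transition of crystal surfaces. I}, J. Physique 48 (1987), 353--367.

\bibitem{ORSW} T.~Oh, T.~Robert, P.~Sosoe, Y.~Wang,
\emph{Invariant Gibbs dynamics for the dynamical sine-Gordon model}, arXiv:2001.09275.

\bibitem{Zine} Y.~Zine,
\emph{Hyperbolic sine-Gordon model beyond the first threshold}, arXiv:2504.07944.

\end{thebibliography}

\end{document}
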